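\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\TR}{\mathrm{Tr}}
\newcommand{\ID}{\mathrm{Id}}
\newcommand{\Sim}{\mathcal S}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Inf}{\mathrm{Inf}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Non-interactive simulation from few samples via the F\"ollmer process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Several parties observe independent samples of a correlated source and try, without communicating, to produce outputs with a prescribed joint law. We ask how many samples they need. For every finite source and any number of parties, we show that a law which can be simulated at all can be simulated within $\varepsilon$ from a number of samples polynomial in $1/\varepsilon$. In particular, approximate non-interactive simulation is decidable for any number of parties. For two parties, where the best general bound was exponential, our bound is also polynomial in the size of the output alphabet and in the inverse of the smallest atom of the source. For non-degenerate Gaussian sources no error is needed: a fixed number of samples simulates every achievable law exactly. The Gaussian result is proved by steering the F\"ollmer process, and the other two by discrete versions of that construction.
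\\
\emph{keywords:} Non-interactive simulation, dimension reduction, stochastic methods.
\end{abstract}

\section{Introduction}

\subsection{Overview}
A \emph{source} for $r$ parties is a probability measure $\mu$ on a product $\Omega_1\times\dots\times\Omega_r$. We draw $n$ independent samples from $\mu$, and party $\nu$ sees their $\nu$-th components $X^\nu\in\Omega_\nu^n$. Using these and private randomness, it outputs one of $k_\nu$ symbols. Its strategy is thus a measurable map $f_\nu$ from $\Omega_\nu^n$ to the simplex of probability vectors in $\R^{k_\nu}$, and the joint law of the outputs is
\begin{equation}\label{eq:law}
P=\E\left[f_1(X^1)\otimes\dots\otimes f_r(X^r)\right]\in\R^m,\qquad m:=k_1\cdots k_r .
\end{equation}
Let $\Sim_n(\mu)$ be the set of laws obtained in this way. These sets increase with $n$, and we write $\Sim(\mu)$ for the closure of their union. The problem of \emph{non-interactive simulation} is to describe $\Sim(\mu)$. It goes back to G\'acs and K\"orner \cite{GK} and Witsenhausen \cite{W}, see \cite{KA,STW} for background.

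Since $n$ is unbounded, it is not even clear that $\Sim(\mu)$ can be computed approximately. For this one needs to know how large $N$ must be for $\Sim_N(\mu)$ to be $\varepsilon$-dense in $\Sim(\mu)$. For two parties with binary outputs, a bound was found by Ghazi, Kamath and Sudan \cite{GKS}. De, Mossel and Neeman \cite{DMN1,DMN2} treated larger output alphabets. To our knowledge, the best general estimate is that of Ghazi, Kamath and Raghavendra \cite{GKR}: for two parties with $k$ outputs each, one may take
\begin{equation}\label{eq:GKR}
N=\exp\left(\mathrm{poly}\left(k,\frac1\varepsilon,\frac1{1-\rho},\log\frac1\alpha\right)\right),
\end{equation}
where $\rho$ is the maximal correlation of the source and $\alpha$ is its smallest atom. Sharper bounds for special binary sources are studied in \cite{SS}.

These works leave three problems. Is there a computable bound for more than two parties? Can \eqref{eq:GKR} be made polynomial? For Gaussian sources, can the dependence on $\varepsilon$ be removed? We answer all three in the affirmative.

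Throughout, $\vert\cdot\vert$ is the Euclidean norm of a vector or the Hilbert-Schmidt norm of a matrix, and $C$ is a universal constant which may change from line to line. For a finite source, $\Omega$ denotes the support of $\mu$ and $\alpha=\min_{z\in\Omega}\mu(z)$. Note that $\vert\Omega\vert\le1/\alpha$.

\subsection{Any number of parties}
The proofs in \cite{GKS,DMN2,GKR} discard the Fourier coefficients of high degree and then pass to Gaussian space by the invariance principle \cite{MOO,mossel}. With three parties the first step fails in general. For instance, if the source consists of three uniform signs conditioned to have product $1$, then characters of any degree are perfectly correlated. Such sources are the subject of a difficult structure theory, begun in \cite{BKM}, and we know of no earlier computable bound that covers all sources. Our first result requires no assumption on $\mu$.

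\begin{theorem}\label{thm:multi}
Let $\mu$ be a finite source for any number of parties and let $\varepsilon\in(0,1)$. For every $P\in\Sim(\mu)$ there exists $P'\in\Sim_N(\mu)$ with $\TV(P,P')\le\varepsilon$, where
\[
N\le\left(\frac{Cm}{\alpha^2\varepsilon}\right)^{40m\vert\Omega\vert}.
\]
\end{theorem}

The set $\Sim_N(\mu)$ is the image of a product of simplices under the explicit multilinear map \eqref{eq:law}, so it can be searched on a finite grid. This gives the following.

\begin{corollary}\label{cor:decide}
There is an algorithm which takes a finite source $\mu$ for any number of parties, a target law $P$ and $\varepsilon>0$, all rational, and computes the total variation distance from $P$ to $\Sim(\mu)$ up to an error $\varepsilon$.
\end{corollary}

Theorem \ref{thm:multi} comes from a statement about arbitrary functions on product spaces. A \emph{minor} of $F\colon\Omega^n\to\R^m$ is a function of $z_1,\dots,z_N\in\Omega$ obtained by substituting, for each argument of $F$, either one of the variables $z_j$ or a constant from $\Omega$. A variable may be used many times, or not at all. Means are always taken with respect to powers of $\mu$.

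\begin{theorem}\label{thm:minor}
Let $\varepsilon\in(0,1)$ and let $F\colon\Omega^n\to\R^m$ satisfy $\vert F\vert\le1$. Then $F$ has a minor $F'$ in at most $(Cm\alpha^{-4}\varepsilon^{-2})^{20m\vert\Omega\vert}$ variables such that
\[
\left\vert\E[F']-\E[F]\right\vert\le\varepsilon .
\]
\end{theorem}

To deduce Theorem \ref{thm:multi}, first approximate $P$ within $\varepsilon/2$ by an element of some $\Sim_n(\mu)$. Then apply Theorem \ref{thm:minor} to $F=f_1\otimes\dots\otimes f_r$, with $\varepsilon/\sqrt m$ in place of $\varepsilon$. Each party can perform the substitution on its own components, so $\E[F']\in\Sim_N(\mu)$. Finally, $\TV\le\frac12\sqrt m\,\vert\cdot\vert$.

\begin{remark}
A minor takes no value that $F$ does not take. Hence a combination of outputs which has probability zero under the original strategies still has probability zero after the reduction.
\end{remark}

\subsection{Two parties}
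The exponent in Theorem \ref{thm:multi} depends on the alphabets. For two parties, private randomness allows us to remove this dependence, and we improve \eqref{eq:GKR} in every parameter.

\begin{theorem}\label{thm:two}
Let $\mu$ be a finite source for two parties, each with at most $k$ outputs, and let $\varepsilon\in(0,1)$. For every $P\in\Sim(\mu)$ there exists $P'\in\Sim_N(\mu)$ with $\TV(P,P')\le\varepsilon$, where
\[
N\le\left(\frac{2k}{\alpha}\right)^{C}\varepsilon^{-80}.
\]
\end{theorem}

We have not tried to optimize the exponents, and we prove no matching lower bound.

\begin{question}
What is the best exponent of $1/\varepsilon$ in Theorem \ref{thm:two}? Is there a universal exponent for any number of parties?
\end{question}

\subsection{Gaussian sources}
Now let $\Omega_\nu=\R^{D_\nu}$ and let $\mu$ be a centered Gaussian measure on $\R^D$, where $D=D_1+\dots+D_r$. The bounds of \cite{DMN1,DMN2,GKR} for such sources tend to infinity as $\varepsilon\to0$. Heilman and Tarter \cite{HT} showed by a variational argument that partitions into $k$ sets of given measures which maximize noise stability, for a positive correlation, are $(k-1)$-dimensional. Our next result applies to every achievable law, whether or not it is extremal, and to any number of parties.

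\begin{theorem}\label{thm:gauss}
Let $\mu$ be a Gaussian source on $\R^D$ with invertible covariance. Then
\[
\Sim(\mu)=\Sim_{(m-1)D}(\mu).
\]
\end{theorem}

For example, two parties who observe standard Gaussians with correlation $\rho\in(-1,1)$, and have $k$ outputs each, never need more than $2(k^2-1)$ samples.

\subsection{Methods}
Our starting point is the work of Eldan, Lehec and Shenfeld \cite{ELS} on the logarithmic Sobolev inequality. They decompose a measure by following the F\"ollmer process together with its conditional covariance matrix. In \cite[Section 5]{ELS} they also multiply the driving noise by adapted projections, so as to spend a total covariance equal to the identity, direction by direction. We spend the covariance of the samples in the same way, but only in directions to which the output law is insensitive. The output law then hardly moves, and the unspent covariance ends up with small rank. That rank is the number of samples still needed.

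This is a form of Eldan's stochastic localization \cite{eldan}. The device of steering it orthogonally to a gradient is not ours. Klartag \cite{klartag} used it to keep the center of a Gaussian on a complex variety, and Eldan, Koehler and Zeitouni \cite{EKZ} used it to preserve the mean of a test function. Proposition \ref{prop:steer} below is a variant of their decompositions.

Finite sources cannot be revealed continuously, so we reveal a block of samples at a time. Two features of the continuous process are kept: the linear part of the output law stays hidden, and the total covariance is preserved. The linear part is carried by a few fresh samples, which replace the whole block, and the error is estimated by matching two moments, as in Lindeberg's method. Substituting linear forms in fewer samples is also the basis of \cite{GKR}, where the forms are random and are substituted all at once. Here they are adapted to the strategies, and no truncation of the degree is needed.

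\subsection{Organization of paper}
Section \ref{sec:follmer} constructs the steered process and proves Theorem \ref{thm:gauss}. Section \ref{sec:descent} sets up its discrete counterpart. Theorems \ref{thm:minor} and \ref{thm:two} are proved in sections \ref{sec:minor} and \ref{sec:two} respectively.

\section{Steering the F\"ollmer process}\label{sec:follmer}

Let $G$ be an $n\times D$ matrix with independent standard Gaussian entries.

\begin{proposition}\label{prop:steer}
Let $F\colon\R^{n\times D}\to\R^m$ be bounded and continuous, and let $\eta>0$. There exist $A\in\R^{n\times D}$ and a positive semidefinite $n\times n$ matrix $\Sigma$ of rank at most $mD$ such that
\[
\left\vert\E[F(A+\Sigma^{1/2}G)]-\E[F(G)]\right\vert\le\eta .
\]
\end{proposition}

\begin{proof}
Set $d=mD$. We may assume that $n>d$. The function
\[
M(A,\Sigma)=\E[F(A+\Sigma^{1/2}G)]
\]
is bounded and continuous for $\Sigma\succeq0$, and smooth for $\Sigma\succ0$. Write $\nabla_j$ for the gradient with respect to the $j$-th column of $A$. Each component $M^l$ solves the heat equation: for every symmetric matrix $E$,
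\begin{equation}\label{eq:heat}
\frac{d}{ds}\Big\vert_{s=0}M^l(A,\Sigma+sE)=\frac12\sum_{j=1}^D\TR\left[E\,\nabla_j^2M^l(A,\Sigma)\right].
\end{equation}
Let $V(A,\Sigma)$ be the $n\times d$ matrix whose columns are the vectors $\Sigma^{1/2}\nabla_jM^l$. Let $(B_t)$ be a standard Brownian motion in $\R^{n\times D}$, and consider the system
\begin{equation}\label{eq:sde}
dA_t=\Sigma_t^{1/2}R_t\,dB_t,\qquad d\Sigma_t=-\Sigma_t^{1/2}R_t^2\,\Sigma_t^{1/2}\,dt,\qquad A_0=0,\quad\Sigma_0=\ID,
\end{equation}
where
\[
V_t=V(A_t,\Sigma_t),\qquad R_t=\tau_t\left(\tau_t\ID+V_tV_t^T\right)^{-1},\qquad\tau_t=\eta^2e^{-t}/d .
\]
If $R_t$ were the identity, $(A_t)$ would be a time change of the F\"ollmer process of the law of $G$, and $\Sigma_t$ would be the conditional covariance of each column of its endpoint. Our $R_t$ is a smooth substitute for the orthogonal projection $\Pi_t$ onto $\ker V_t^T$, which has corank at most $d$. Diagonalizing $V_tV_t^T$ gives
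\begin{equation}\label{eq:R}
\Pi_t\preceq R_t^2\preceq\ID,\qquad\vert R_tV_t\vert^2\le d\,\sup_{s\ge0}\frac{\tau_t^2s}{(\tau_t+s)^2}=\frac{\eta^2e^{-t}}4 .
\end{equation}
The coefficients of \eqref{eq:sde} are smooth, and \eqref{eq:R} implies $e^{-t}\ID\preceq\Sigma_t\preceq\ID$. In particular the diffusion coefficient is bounded, and the solution exists for all times.

Let $M_t=M(A_t,\Sigma_t)$. By \eqref{eq:heat}, the drift terms in It\^o's formula for $M_t$ cancel. Hence
\[
\E\left[\vert M_t-M_0\vert^2\right]=\E\left[\int_0^t\vert R_sV_s\vert^2\,ds\right]\le\eta^2 .
\]
The matrices $\Sigma_t$ decrease to a limit $\Sigma_\infty$. The martingale $(A_t)$ converges too, since $\E[\vert A_t\vert^2]=D\,\E[\TR(\ID-\Sigma_t)]\le nD$. By continuity,
\[
\E\left[\vert M(A_\infty,\Sigma_\infty)-M_0\vert^2\right]\le\eta^2 .
\]
Finally, let $\lambda_{d+1}$ denote the $(d+1)$-th largest eigenvalue. By \eqref{eq:R},
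\[
-\frac d{dt}\TR[\Sigma_t]=\TR[\Sigma_tR_t^2]\ge\TR[\Sigma_t\Pi_t]\ge\lambda_{d+1}(\Sigma_t)\ge\lambda_{d+1}(\Sigma_\infty).
\]
The left-hand side is integrable on $[0,\infty)$, so $\Sigma_\infty$ has rank at most $d$ almost surely. Some realization of $(A_\infty,\Sigma_\infty)$ therefore has both required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
We may assume that $m\ge2$. Set $d=(m-1)D$ and let $K$ be the covariance of $\mu$.

We first check that $\Sim_d(\mu)$ is compact. The strategies of each party form a weak-$*$ compact subset of an $L^\infty$ space over Lebesgue measure. Since $K$ is invertible, the $d$ samples have a joint density. This density is an $L^1$ limit of finite sums of products of integrable functions, one for each party. So the map \eqref{eq:law} is jointly weak-$*$ continuous, and its image is compact.

Continuous strategies are dense in $L^1$ among all strategies. It is therefore enough to show that a law $P$ produced by continuous strategies, from any number $n$ of samples, is a limit of elements of $\Sim_d(\mu)$. Write the samples as the rows of $X=GK^{1/2}$, so that each party sees some of the columns of $X$. Apply Proposition \ref{prop:steer} to the first $m-1$ components of $f_1\otimes\dots\otimes f_r$, viewed as a function of $G$. These determine the last component. We find that the same strategies, evaluated at $AK^{1/2}+\Sigma^{1/2}X$, produce a law arbitrarily close to $P$, for some $\Sigma$ of rank at most $d$.

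Write $\Sigma=TT^T$ with $T$ of size $n\times d$, and let $X'$ be a matrix of $d$ samples. Then $AK^{1/2}+TX'$ has the same law as $AK^{1/2}+\Sigma^{1/2}X$. Each party can compute its columns of this matrix from its own columns of $X'$, which completes the proof.
\end{proof}

\section{Descent in discrete time}\label{sec:descent}

For finite sources we lower the number of samples in steps. Fixing a typical one of $N$ samples at random moves the output law by an amount whose variance can be of order $1/N$, and this just fails to be summable. The next lemma says that any polynomial gain is enough.

\begin{lemma}\label{lem:descent}
Let $(\mathcal C_N)_{N\ge1}$ be subsets of the unit ball of $\R^m$, and let $\beta,c>0$ and $N_0\ge2$. Suppose that for every $N>N_0$ and $P\in\mathcal C_N$, there exist an integer $1\le\ell\le N/2$ and a random point $P'\in\mathcal C_{N-\ell}$ such that
\begin{equation}\label{eq:cost}
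4\left\vert\E[P']-P\right\vert+\E\left[\vert P'-P\vert^2\right]\le\beta\,\ell N^{-1-c}.
\end{equation}
Then for every $P_0\in\bigcup_n\mathcal C_n$ there exists $P\in\bigcup_{N\le N_0}\mathcal C_N$ with
\[
\vert P-P_0\vert^2\le\frac\beta c\left(\frac{N_0}2\right)^{-c}.
\]
\end{lemma}

\begin{proof}
Start at $P_0$, and suppose that we have reached $P\in\mathcal C_N$ with $N>N_0$. Since $\vert P-P_0\vert\le2$, expanding the square gives
\[
\E\left[\vert P'-P_0\vert^2\right]\le\vert P-P_0\vert^2+\beta\,\ell N^{-1-c}\le\vert P-P_0\vert^2+\beta\int_{N-\ell}^Nt^{-1-c}\,dt .
\]
Move to a realization of $P'$ which satisfies the same bound, and repeat. The intervals of integration do not overlap and are contained in $[N_0/2,\infty)$.
\end{proof}

We shall use the Fourier expansion on product spaces. On a probability space with $p+1$ points, each of mass at least $\alpha$, let $\chi_0=1,\chi_1,\dots,\chi_p$ be an orthonormal basis and put $\chi=(\chi_1,\dots,\chi_p)$. Then
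\begin{equation}\label{eq:chi}
\E[\chi]=0,\qquad\E[\chi\chi^T]=\ID,\qquad\vert\chi\vert^2\le1/\alpha .
\end{equation}
A vector-valued function of $N$ variables can be written $F=\sum_\sigma\hat F(\sigma)\chi_\sigma$, where $\sigma\in\{0,\dots,p\}^N$ and $\chi_\sigma(z)=\prod_i\chi_{\sigma_i}(z_i)$. If $\vert F\vert\le1$ then $\sum_\sigma\vert\hat F(\sigma)\vert^2\le1$. We write $\vert\sigma\vert$ for the size of the support of $\sigma$.

\section{Minors}\label{sec:minor}

In this section we prove Theorem \ref{thm:minor}. The idea is to find $w^2$ coordinates on which the linear part of $F$ is nearly the same, and to replace them by $w$ copies of one fresh variable and a balanced list of constants. The constants reveal almost nothing about the linear part, while the repeated variable restores its variance.

We may assume that $p=\vert\Omega\vert-1\ge1$. Set $d=mp$.

\begin{proposition}\label{prop:minor}
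Let $N\ge(6/\alpha)^{20d}$, let $F\colon\Omega^N\to\R^m$ satisfy $\vert F\vert\le1$, and let $P=\E[F]$. There exist $1\le\ell\le N/2$ and a random minor of $F$ in $N-\ell$ variables whose mean $P'$ satisfies \eqref{eq:cost} with $\beta=C\alpha^{-3}$ and $c=1/(20d)$.
\end{proposition}

\begin{proof}
\emph{Choice of the block.} Write the part of $F$ of degree one as $\sum_iD_i\chi(z_i)$, where $D_i\in\R^{m\times p}$. Since $\sum_i\vert D_i\vert^2\le1$, at least $N/2$ of the $D_i$ lie in the ball of radius $\sqrt{2/N}$ about the origin. Let $\eta=6N^{-1/(20d)}\le1$. This ball is covered by at most $(3/\eta)^d\le N^{1/20}/2$ balls of radius $\eta\sqrt{2/N}$ centered in it. Hence there are a set $I$ of at least $N^{19/20}$ coordinates and a matrix $\bar D$ such that
\begin{equation}\label{eq:cluster}
\vert\bar D\vert^2\le\frac2N,\qquad\vert D_i-\bar D\vert^2\le\frac{2\eta^2}N\quad\text{for all }i\in I .
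\end{equation}
Let $w=\lfloor N^{1/20}\rfloor$, $L=w^2$ and $\theta=L/\vert I\vert$. For $B\subset I$, let $W_j(B)$ be the sum of $\vert\hat F(\sigma)\vert^2$ over those $\sigma$ whose support is a subset of $B$ of size $j$. A uniformly random $B\subset I$ of size $L$ contains a given set of size $j$ with probability at most $\theta^j$. So the expectation of $\sum_{j\ge1}\theta^{-j}W_j(B)$ is at most $1$, and we can fix $B$ of size $L$ with
\[
W_j(B)\le\theta^j\quad\text{for all }j\ge1 .
\]
Let $H=\E[F\mid z_B]$, and let $H_j$ be its part of degree $j$. Then $H_0=P$ and $H_1=\sum_{i\in B}D_i\chi(z_i)$. By Cauchy-Schwarz and \eqref{eq:chi}, at every point of $\Omega^B$,
\begin{equation}\label{eq:Hj}
\vert H_j\vert\le\theta^{j/2}\Big(\sum_{i\in B}\vert\chi(z_i)\vert^2\Big)^{j/2}\le\xi^j,\qquad\text{where }\ \xi^2:=\frac{\theta L}\alpha\le\frac{N^{-3/4}}\alpha\le\frac14 .
\end{equation}

\emph{The substitution.} Divide $[0,L-w)$ into intervals of lengths $(L-w)\mu(z)$, one for each $z\in\Omega$. Let $U$ be uniform on $[0,1)$. For $1\le t\le L-w$, let $c_t$ be the symbol whose interval contains $t-1+U$. The number of occurrences of $z$ has mean $(L-w)\mu(z)$ and differs from this mean by at most $1$. Consequently $S:=\sum_t\chi(c_t)$ satisfies
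\[
\vert S\vert\le\vert\Omega\vert\,\alpha^{-1/2}\le\alpha^{-3/2}.
\]
Let $g$ be a fresh variable with law $\mu$, and let $Z=(Z_i)_{i\in B}$ be a uniformly random arrangement of the list
\[
\underbrace{g,\dots,g}_{w\text{ times}},\ c_1,\dots,c_{L-w}.
\]
Let $\mathcal F$ be the $\sigma$-field generated by $U$ and the arrangement. Given $\mathcal F$, substituting $Z$ for $z_B$ defines a minor of $F$ in $N-\ell$ variables, where $\ell=L-1$. Its mean is $P'=\E[H(Z)\mid\mathcal F]$.

The vector $Z$ is exchangeable and each $Z_i$ has law $\mu$. Put $\Gamma=\E[\chi(Z_i)\chi(Z_j)^T]$ for $i\ne j$. Computing the second moment of $\sum_i\chi(Z_i)=S+w\chi(g)$ in two ways gives
\[
L\,\ID+L(L-1)\Gamma=\E[SS^T]+w^2\,\ID .
\]
Because $L=w^2$, the main terms cancel, and
\begin{equation}\label{eq:Gamma}
\vert\Gamma\vert\le\frac{\alpha^{-3}}{L(L-1)} .
\end{equation}

\emph{The mean of $P'$.} We have $\E[H_1(Z)]=0$. By Cauchy-Schwarz and \eqref{eq:Gamma},
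\[
\left\vert\E[H_2(Z)]\right\vert\le W_2(B)^{1/2}\binom L2^{1/2}\vert\Gamma\vert\le\theta L\vert\Gamma\vert\le2\alpha^{-3}N^{-19/20}.
\]
By \eqref{eq:Hj}, the terms of higher degree contribute at most $2\xi^3\le2\alpha^{-3/2}N^{-9/8}$. Therefore
\begin{equation}\label{eq:bias}
\left\vert\E[P']-P\right\vert\le4\alpha^{-3}N^{-19/20}.
\end{equation}

\emph{The fluctuation of $P'$.} Let $Y=\sum_{i\in B}(D_i-\bar D)\chi(Z_i)$. Since $g$ is independent of $\mathcal F$,
\[
\E[H_1(Z)\mid\mathcal F]=\bar DS+\E[Y\mid\mathcal F].
\]
By \eqref{eq:cluster} and \eqref{eq:Gamma} we have $\vert\bar DS\vert^2\le2\alpha^{-3}/N$ and
\[
\E[\vert Y\vert^2]\le\frac{2\eta^2}N\big(L+L(L-1)\vert\Gamma\vert\big)\le\frac{2\eta^2}N\left(L+\alpha^{-3}\right).
\]
The terms of degree at least two sum to at most $2\xi^2$ in norm. Hence
\begin{equation}\label{eq:var}
\E\left[\vert P'-P\vert^2\right]\le C\,\frac{\eta^2L+\alpha^{-3}}N .
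\end{equation}
Since $\eta^2=36N^{-1/(10d)}$ and $N^{1/10}/8\le\ell\le L\le2\ell$, the right-hand sides of \eqref{eq:bias} and \eqref{eq:var} are both at most $C\alpha^{-3}\ell N^{-1-1/(20d)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minor}]
Let $\mathcal C_N$ be the set of means of minors of $F$ in $N$ variables. A minor of a minor is a minor, so Proposition \ref{prop:minor} verifies the hypothesis of Lemma \ref{lem:descent} for any $N_0\ge(6/\alpha)^{20d}$. We obtain a minor $F'$ in at most $N_0$ variables with
\[
\left\vert\E[F']-\E[F]\right\vert^2\le Cd\,\alpha^{-3}N_0^{-1/(20d)}.
\]
Take $N_0=(Cd\,\alpha^{-3}\varepsilon^{-2})^{20d}$ with $C$ large, and use $d\le m\vert\Omega\vert\le m/\alpha$.
\end{proof}

\section{Two parties}\label{sec:two}

In this section we prove Theorem \ref{thm:two}. The large exponent in the previous section came from looking for coordinates with similar linear parts. With two parties we can instead project the linear part away, as in section \ref{sec:follmer}. The projected samples are no longer symbols of the alphabet, but each party can realize them on average by private randomness.

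Write $\mathcal X,\mathcal Y$ for the supports of the two marginals, and set $p=\vert\mathcal X\vert-1$ and $q=\vert\mathcal Y\vert-1$. We may assume that both parties have exactly $k\ge2$ outputs, because unused symbols can be added and afterwards merged with a used one. We regard $\Omega$ as the set of edges of a bipartite graph on $\mathcal X\sqcup\mathcal Y$.

If this graph is disconnected, each sample gives the parties a common bit, both values of which have probability at least $\alpha$. From $N$ samples they get a common random string whose atoms have mass at most $(1-\alpha)^N$. They can then approximate any law within $k^2(1-\alpha)^N$, and the theorem follows. So we assume that the graph is connected.

By the singular value decomposition, there are orthonormal bases $(\chi_s)$ and $(\psi_t)$ for the two marginals, with $\chi_0=\psi_0=1$, such that
\[
\E[\chi_s(x)\psi_t(y)]=\rho_s\mathbf 1_{\{s=t\}},\qquad\rho_0=1,\qquad0\le\rho_s\le\rho:=1-\alpha^2/2\quad(s\ge1).
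\]
The last bound is from \cite{mossel}, and we recall the reason. The function $\chi_s$ takes a value of modulus at least $1$ and a value of the opposite sign. The corresponding vertices are joined by a path with at most $1/\alpha$ edges, each of mass at least $\alpha$. By Cauchy-Schwarz along this path, $2-2\rho_s=\E[(\chi_s(x)-\psi_s(y))^2]\ge\alpha^2$.

Set $\Lambda=2k/\alpha$, and write $u\lesssim v$ when $u\le\Lambda^Cv$.

\begin{proposition}\label{prop:two}
There is a universal constant $C_0$ such that the following holds. If $N\ge\Lambda^{C_0}$ and $P\in\Sim_N(\mu)$, then there exist $1\le\ell\le N/2$ and a random $P'\in\Sim_{N-\ell}(\mu)$ satisfying \eqref{eq:cost} with $\beta\lesssim1$ and $c=1/40$.
\end{proposition}

\begin{proof}
Let $P=\E[f(x)\otimes g(y)]$, and set
\[
L=\lfloor N^{1/5}\rfloor,\qquad\theta=\frac{8L}{(1-\rho)N}\lesssim\frac LN,\qquad\xi^2=\frac{2\theta L}\alpha\lesssim\frac{L^2}N,\qquad\delta=\Lambda^2L^{-1/8},\qquad d=k^2(p+q).
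\]
For $C_0$ large we have $\xi\le1/4$, $\delta\le1/2$ and $d\le L/2$.

\emph{Choice of the block.} Define
\[
\Inf_i(f)=\sum_{\omega:\,\omega_i\ne0}\rho^{\vert\omega\vert-1}\vert\hat f(\omega)\vert^2,
\]
and likewise for $g$. We use the elementary bound $\binom hj\rho^{h-j}\le(1-\rho)^{-j}$. With $j=1$ it gives $\sum_i\Inf_i(f)\le(1-\rho)^{-1}$. So there is a set $I$ of at least $N/2$ coordinates on which
\begin{equation}\label{eq:inf}
\Inf_i(f)+\Inf_i(g)\le\theta/L .
\end{equation}
Given $B\subset I$, split a multi-index as $\omega=(\sigma,\kappa)$, with $\sigma$ on $B$ and $\kappa$ on its complement. Put
\[
u(\sigma)^2=\sum_\kappa\rho^{\vert\kappa\vert}\vert\hat f(\sigma,\kappa)\vert^2,\qquad U_j=\sum_{\vert\sigma\vert=j}u(\sigma)^2,
\]
and define $v(\tau)$ and $V_j$ from $g$ in the same way. If $B$ is a uniformly random subset of $I$ of size $L$, then
\[
\E[U_j]\le\sum_{\vert\omega\vert\ge j}\vert\hat f(\omega)\vert^2\binom{\vert\omega\vert}j\left(\frac{2L}N\right)^j\rho^{\vert\omega\vert-j}\le\left(\frac\theta4\right)^j,
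\]
and similarly for $V_j$. Thus $\sum_{j\ge1}\theta^{-j}(U_j+V_j)$ has expectation at most $2/3$. We fix $B$ of size $L$ such that $U_j,V_j\le\theta^j$ for all $j\ge0$, the case $j=0$ being automatic.

\emph{The output law as a polynomial.} Encode $x_B\in\mathcal X^B$ by the $L\times p$ matrix $a$ with rows $\chi(x_i)$, and $y_B\in\mathcal Y^B$ by the $L\times q$ matrix $b$ with rows $\psi(y_i)$. Averaging $f\otimes g$ over the samples outside $B$ gives
\[
\Psi(a,b)=\sum_{\sigma,\tau}c(\sigma,\tau)\,a^\sigma b^\tau,\qquad c(\sigma,\tau)=\sum_\kappa\Big(\prod_{i\notin B}\rho_{\kappa_i}\Big)\hat f(\sigma,\kappa)\otimes\hat g(\tau,\kappa).
\]
Here $a^\sigma=\prod_{i:\,\sigma_i\ne0}a_{i,\sigma_i}$, and $\kappa$ runs over the multi-indices common to both bases. We regard $\Psi$ as a polynomial in arbitrary real matrices, and let $\Psi_j$ be its homogeneous part of degree $j$. By Cauchy-Schwarz, $\vert c(\sigma,\tau)\vert\le u(\sigma)v(\tau)$ and $\sum_{\vert\sigma\vert=j}u(\sigma)\vert a^\sigma\vert\le\theta^{j/2}\vert a\vert^j$, and similarly for $b$. Hence
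\begin{equation}\label{eq:Psij}
\vert\Psi_j(a,b)\vert\le(j+1)\xi^j\qquad\text{whenever }\vert a\vert^2,\vert b\vert^2\le2L/\alpha .
\end{equation}

Let $\mathcal K_{\mathcal X}$ be the convex hull of $\chi(\mathcal X)$, and define $\mathcal K_{\mathcal Y}$ similarly. Suppose that the rows of $a$ lie in $\mathcal K_{\mathcal X}$ and those of $b$ lie in $\mathcal K_{\mathcal Y}$. Then the first party can privately draw independent symbols $x_i$ with $\E[\chi(x_i)]=a_i$, and the second party can do likewise. Since $\Psi$ is affine in each row, the resulting output law is $\Psi(a,b)$. Note also that $\mathcal K_{\mathcal X}$ contains every $h$ with $\vert h\vert\le\sqrt\alpha$, because $1+\langle h,\chi\rangle$ is then a probability density under which $\chi$ has mean $h$. The same holds for $\mathcal K_{\mathcal Y}$.

\emph{The projection.} The linear form $\Psi_1$ has $k^2$ components, and each is a sum of scalar products with the $p+q$ columns of $a$ and $b$. Collect these coefficient vectors as the columns of an $L\times d$ matrix $T$. By \eqref{eq:inf}, each row of $T$ has squared norm at most $\theta/L$. Let $\Pi$ be the spectral projection of $TT^T$ onto the eigenvalues larger than $\theta L^{-1/2}$. Its rank $d'$ is at most $d$. Since $\Pi\preceq\theta^{-1}L^{1/2}\,TT^T$, we have
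\begin{equation}\label{eq:Pi}
\Pi_{ii}\le L^{-1/2},\qquad\vert(\ID-\Pi)T\vert^2\le d\,\theta L^{-1/2}.
\end{equation}
Write $\Pi=OO^T$, where $O$ has $d'$ orthonormal columns.

From now on, $(a,b)$ encodes $L$ independent samples from $\mu$, which will be fixed and made public. Let $(a',b')$ encode $d'$ fresh samples, and set
\[
\tilde a=(\ID-\Pi)a+Oa',\qquad\tilde b=(\ID-\Pi)b+Ob'.
\]
Because $(\ID-\Pi)^2+OO^T=\ID$, the pair $(\tilde a,\tilde b)$ is centered and has the same covariance as $(a,b)$. Moreover $\vert\tilde a\vert^2\le\vert a\vert^2+\vert a'\vert^2\le2L/\alpha$, and the same holds for $\tilde b$. Define
\[
\bar P=\E\left[\Psi\big((1-\delta)\tilde a,(1-\delta)\tilde b\big)\,\middle\vert\,a,b\right].
\]
By \eqref{eq:Psij}, $\vert\bar P\vert\le2$.

\emph{$\bar P$ is achievable with high probability.} Let $\mathcal E$ be the event that all entries of $\Pi a$ and $\Pi b$ have modulus at most $L^{-1/8}$. We have $\sum_j\Pi_{ij}^2=\Pi_{ii}$, so Hoeffding's inequality, \eqref{eq:chi} and \eqref{eq:Pi} give
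\[
\mathbb P(\mathcal E^c)\le2L(p+q)\exp\left(-\alpha L^{1/4}/2\right)\le N^{-2}
\]
if $C_0$ is large. On $\mathcal E$, and for every value of $a'$, each row of $\tilde a-a=Oa'-\Pi a$ has norm at most
\[
\sqrt{d/\alpha}\;L^{-1/4}+\sqrt p\;L^{-1/8}\le\delta\sqrt\alpha ,
\]
where we used $p,q\le1/\alpha$. Thus each row of $(1-\delta)\tilde a$ has the form $(1-\delta)a_i+\delta h$ with $\vert h\vert\le\sqrt\alpha$, and so lies in $\mathcal K_{\mathcal X}$. The same argument applies to $\tilde b$.

Once $(a,b)$ is fixed, the first party can compute $\tilde a$ from its components of the fresh samples, and the second party can compute $\tilde b$. Therefore on $\mathcal E$ we have $\bar P\in\Sim_{N-\ell}(\mu)$, where $\ell=L-d'\ge L/2$. Let $P'=\bar P$ on $\mathcal E$, and let $P'$ be any fixed element of $\Sim_{N-\ell}(\mu)$ otherwise. Replacing $\bar P$ by $P'$ changes the left-hand side of \eqref{eq:cost} by at most $CN^{-2}$, so it remains to estimate that quantity for $\bar P$.

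\emph{Mean and fluctuation.} We have $P=\E[\Psi(a,b)]$. The linear terms have mean zero, and equality of the covariances gives $\E[\Psi_2(\tilde a,\tilde b)]=\E[\Psi_2(a,b)]$. Only the monomials $a_{i,s}b_{i,s}$ contribute to the latter, so its norm is at most $\sqrt{U_1V_1}\le\theta$. Together with \eqref{eq:Psij}, this yields
\[
\left\vert\E[\bar P]-P\right\vert\le2\delta\theta+C\xi^3\lesssim\frac LN\left(L^{-1/8}+L^2N^{-1/2}\right).
\]
Next, the fresh samples are centered, so
\[
\E[\Psi_1(\tilde a,\tilde b)\mid a,b]=\Psi_1\big((\ID-\Pi)a,(\ID-\Pi)b\big).
\]
This is a linear form in $(a,b)$ with coefficient matrix $(\ID-\Pi)T$. The entries of $a$ are orthonormal random variables, and so are those of $b$. Hence its second moment is at most $2\vert(\ID-\Pi)T\vert^2$. By \eqref{eq:Psij}, all other terms of $\bar P-P$ sum to at most $C\xi^2$ in norm. Using \eqref{eq:Pi}, we get
\[
\E\left[\vert\bar P-P\vert^2\right]\le4d\,\theta L^{-1/2}+C\xi^4\lesssim\frac LN\left(L^{-1/2}+L^3N^{-1}\right).
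\]
Since $L=\lfloor N^{1/5}\rfloor$ and $L\le2\ell$, both bounds are $\lesssim\ell N^{-1-1/40}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Apply Lemma \ref{lem:descent} with $\mathcal C_N=\Sim_N(\mu)$. By Proposition \ref{prop:two}, for every integer $N_0\ge\Lambda^{C_0}$, each element of $\bigcup_n\Sim_n(\mu)$ lies within Euclidean distance $\Lambda^CN_0^{-1/80}$ of $\Sim_{N_0}(\mu)$. Total variation is at most $k/2$ times Euclidean distance. Taking $N_0=\lfloor\Lambda^{C'}\varepsilon^{-80}\rfloor$, for a large universal constant $C'$, therefore makes the error at most $\varepsilon/2$. Finally, every element of $\Sim(\mu)$ is within $\varepsilon/2$ of $\bigcup_n\Sim_n(\mu)$.
\end{proof}

\end{document}
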